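\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Dependent Rounding for Matroid Polytopes\\ without the Union Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how to round a point of a matroid base polytope to a base while keeping many other functions close to their fractional values. Swap rounding and pipage rounding rely on a union bound, so their error grows with the number of functions. We give a procedure, \emph{monitored rounding}, whose error depends only on a local parameter $\Delta$: the number of functions that one element affects or, more generally, the sum of the squares of its contributions. It preserves marginals and runs in expected polynomial time. The functions may be linear, or monotone submodular, or the covering and packing numbers of other matroids. For linear functions and for matroids, the error is the smaller of the Koml\'os bound $O(\sqrt\Delta)$ and the Chernoff bound for only $\Delta$ events.

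Some consequences are the following.
\begin{itemize}
\item In any matroid we find a degree-bounded base of at most optimal cost with additive violation $O(\sqrt\Delta)$. For a monotone submodular objective we obtain a $(1-1/e-\eps)$-approximation with violation $O_\eps(\sqrt\Delta)$.
\item A fractional base that is fractionally independent in $\Delta$ other matroids can be rounded, at no extra cost, to a base that splits into $O(\log\Delta/\log\log\Delta)$ independent sets in each of them. This is optimal. The previous bound was $\Delta$.
\item Any number of monotone submodular objectives can be approximated simultaneously within $1-1/e-\eps$ by a single base, if no element contributes more than a $\mathrm{poly}(\eps)/\log\Delta$ fraction of any target.
\end{itemize}
\end{abstract}

\section{Introduction}

Many approximation algorithms end by rounding a point $x$ of a matroid base polytope $B(\cM)$ to a base $R$. The matroid constraint must hold exactly, and several other quantities should not move much. Chekuri, Vondr\'ak and Zenklusen \cite{CVZ} gave a general solution. Under their randomized swap rounding, linear functions obey Chernoff bounds and monotone submodular functions obey a lower-tail bound. A union bound then controls $m$ functions at the price of a $\log m$ term.

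This price appears in all the applications in \cite{CVZ}, and that paper points to two signs that it may be avoidable when each element affects only $\Delta\ll m$ functions. For partition matroids and linear functions, the Lov\'asz Local Lemma replaces $\log m/\log\log m$ by $\log\Delta/\log\log\Delta$ \cite{LLRS,S06}. For general matroids, iterated relaxation gives additive error $O(\Delta)$ \cite{KLS}, which is incomparable with the Chernoff bound. We show that $m$ can be removed altogether, for every matroid and for nonlinear functions as well.

\medskip\noindent{\bf Background:}
For linear functions the question belongs to discrepancy theory. Bansal and Nagarajan \cite{BN} observed that a face of a matroid polytope leaves enough freedom for a discrepancy walk, and obtained error $O(\sqrt\Delta\log n)$ on $n$ elements. Bansal \cite{Ban19} combined error $O(\Delta)$ with concentration, and B\'erczi, Liu, Reis and Tarnawski \cite{BLRT} extended the bound of \cite{KLS} to weighted constraints. Without a matroid constraint, the bound $O(\sqrt\Delta)$ is the Koml\'os conjecture. It was proved recently by Guo, Fang and Lu \cite{GFL1} (see also \cite{KL}), who then found a polynomial-time algorithm \cite{GFL2} (see also \cite{Ban26}). Ercan \cite{Ercan} extended the existence result to strongly base-orderable matroids, where exchanges can be made independently of each other.

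Less is known for nonlinear functions. When the side constraints are themselves matroids, the iterative refinement of Linhares, Olver, Swamy and Zenklusen \cite{LOSZ} violates each by a factor of $\Delta$. The Local Lemma does not apply directly, since an element lies in exponentially many rank constraints. A submodular function causes a similar difficulty, since it may depend on arbitrarily many elements while its value stays bounded.

\subsection{Our work}

Let $\cM$ be a matroid on a set $N$ of $n\ge2$ elements. The letter $C$ denotes absolute constants, and logarithms are natural. We begin with the simplest case of our results.

\begin{theorem}\label{thm:linear}
Let $x\in B(\cM)$, and let $A\in\RR^{m\times N}$ have columns of Euclidean norm at most $1$. In expected polynomial time one can sample a base $R$ such that $\E[\one_R]=x$ and, with probability one,
$\|A\one_R-Ax\|_\infty\le C$.
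\end{theorem}

Our first main result allows every row of $A$ to be a whole matroid. A \emph{side constraint} is a loopless matroid $\cM_i$ on a nonempty set $N_i\subseteq N$, with rank function $r_i$ and weights $a_{ij}\in(0,1]$ for $j\in N_i$. We put $a_{ij}=0$ for $j\notin N_i$. Its \emph{load} and \emph{strength} at $x$ are
\[
\load_i(x)=\max_{\emptyset\ne X\subseteq N_i}\frac{\sum_{j\in X}a_{ij}x_j}{r_i(X)},
\qquad
\str_i(x)=\min_{X:\,r_i(X)<r_i(N_i)}\frac{\sum_{j\in N_i\setminus X}a_{ij}x_j}{r_i(N_i)-r_i(X)}.
\]
If $\cM_i$ has rank one, both equal $\sum_ja_{ij}x_j$. For unit weights, Edmonds' covering and packing theorems (see \cite{Schrijver}) say that $R\cap N_i$ splits into $\lceil\load_i(\one_R)\rceil$ independent sets of $\cM_i$ and contains $\lfloor\str_i(\one_R)\rfloor$ disjoint bases of $\cM_i$. Define
\[
\dev_\Delta(q)=\begin{cases}\sqrt{q\log\Delta}&\text{if }q\ge\log\Delta,\\[1mm]
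\log\Delta\,/\log(e\log\Delta/q)&\text{if }1\le q<\log\Delta.\end{cases}
\]
Up to a constant, this is the deviation that the Chernoff bound gives for $\Delta$ sums of mean $q$.

\begin{theorem}\label{thm:matroid}
Let $x\in B(\cM)$ and $\Delta\ge3$, and consider any number of side constraints with $\sum_ia_{ij}^2\le\Delta$ for all $j$. Put $q_i=\max\{1,\load_i(x)\}$ and $p_i=\str_i(x)$. In expected polynomial time one can sample a base $R$ of $\cM$ such that $\E[\one_R]=x$ and, with probability one, for all $i$,
\begin{align*}
\load_i(\one_R)&\le q_i+C\min\{\sqrt\Delta,\ \dev_\Delta(q_i)\},\\
\str_i(\one_R)&\ge p_i-C\min\{\sqrt\Delta,\ \sqrt{p_i\log\Delta}\}.
\end{align*}
Given $c\in\RR^N$, the guarantee $\E[\one_R]=x$ may be replaced by $c(R)\le\ip cx$.
\end{theorem}

Theorem~\ref{thm:linear} follows by taking the positive and negative parts of each row as two side constraints of rank one, with $\Delta=3$. Our second main result is a local form of the submodular tail bound \cite[Theorem 1.4]{CVZ}. All submodular functions in this paper vanish on $\emptyset$.

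\begin{theorem}\label{thm:submod}
In the setting of Theorem~\ref{thm:matroid}, let $\eps\in(0,1]$, and let $f_0,f_1,\dots,f_k$ be monotone submodular functions with multilinear extensions $F_0,\dots,F_k$. Suppose that $f_1,\dots,f_k$ have marginal values in $[0,1]$ and that
\[
\sum_ia_{ij}^2+\sum_{i\ge1}f_i(\{j\})^2\le\Delta\qquad\text{for all }j\in N.
\]
There is a random base $R$ with $\E[\one_R]=x$ such that:
\begin{itemize}
\item[(a)] with probability one, the bounds of Theorem~\ref{thm:matroid} hold with $C\eps^{-4}$ in place of $C$;
\item[(b)] with probability one, $f_i(R)\ge(1-\eps)F_i(x)-C\eps^{-5}\log\Delta$ for all $i\ge1$;
\item[(c)] $\E[f_0(R)]\ge(1-\eps)F_0(x)-\eps f_0(N)/n$.
\end{itemize}
It can be sampled in expected polynomial time given oracles for the $F_i$. Value oracles for the $f_i$ suffice if (a) and (b) may fail with probability $2^{-n}$.
\end{theorem}

The orders $\sqrt\Delta$ and $\log\Delta/\log\log\Delta$ in Theorem~\ref{thm:matroid} cannot be improved, and the error in Theorem~\ref{thm:submod}(a) must grow as a power of $1/\eps$. We do not claim that our powers of $\eps$ are the best ones. We also show that no negatively correlated rounding, and hence no version of swap or pipage rounding, satisfies Theorem~\ref{thm:linear}. Unlike those procedures, ours needs to know the functions that it controls.

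\medskip\noindent{\bf Techniques:}
The rounding is a walk in the faces of $B(\cM)$, and it owes its central idea to the Koml\'os algorithm of Guo, Fang and Lu \cite{GFL2}, which in turn builds on \cite{BJ,GK}. From \cite{GFL2} we take the weighted Gram matrix of squared coefficients, its diagonal reserve, the removal of dominant entries, and the dimension count that finds a direction of nonpositive curvature. Theorem~\ref{thm:linear} by itself is close to a combination of \cite{GFL2} and \cite{BN}. Theorems~\ref{thm:matroid} and~\ref{thm:submod} need three further ingredients.

The first is an abstract local lemma for walks (Lemma~\ref{lem:local}). It controls nonlinear functions, which may be created, changed and split adaptively during the walk. The second is a way to follow a matroid by such functions. We refine its principal partition as the point moves, in the spirit of \cite{LOSZ}, so that exponentially many rank constraints act like one linear constraint that splits from time to time. The third is a new extension of a monotone submodular function (Lemma~\ref{lem:ext}). The multilinear extension is convex along each swap $e_j-e_{j'}$, but our walk cannot move along single swaps. Our extension loses a factor $1-\eps$ and has a positive semidefinite Hessian on a whole \emph{subspace} of feasible directions, of dimension proportional to the number of fractional variables.

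\medskip\noindent{\bf Applications:}
We revisit the three settings of \cite{CVZ}.

\medskip\noindent\emph{Optimization over bases with sparse linear constraints.}
We reduce the violation for minimum-cost degree-bounded bases from $O(\min\{\Delta,\sqrt\Delta\log n\})$ \cite{KLS,BN} to $O(\sqrt\Delta)$, and we allow submodular objectives. For spanning trees this gives a $(1-1/e-\eps)$-approximation with upper and lower degree bounds violated by an additive $O(\eps^{-4})$.

\medskip\noindent\emph{Minimax problems and several matroids.}
The ratio $O(\log m/\log\log m)$ of \cite{CVZ} becomes $O(\log\Delta/\log\log\Delta)$. The same bound holds for the multi-matroid problem of \cite{LOSZ}, an exponential improvement. Also, $\Delta$ matroids with $p$ disjoint bases each have $\lfloor\Omega(p/\log\Delta)\rfloor$ disjoint common spanning sets.

\medskip\noindent\emph{Multiobjective optimization.}
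For small elements, the number of submodular objectives becomes irrelevant.

\medskip\noindent{\bf Organization:}
Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:alg} describes the procedure and Section~\ref{sec:local} proves the local lemma. Sections~\ref{sec:degree}--\ref{sec:multi} contain the applications. Appendix~\ref{app:levels} sets up parameters shared by the proofs of Theorem~\ref{thm:matroid} (Appendix~\ref{app:matroid}) and Theorem~\ref{thm:submod} (Appendix~\ref{app:submod}). The lower bounds are in Appendix~\ref{app:lower}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Faces of the base polytope.}
If $r$ is the rank function of $\cM$, then $B(\cM)$ consists of all $x\ge0$ with $x(N)=r(N)$ and $x(X)\le r(X)$ for all $X$. For $x\in B(\cM)$ we write $S=\{j:0<x_j<1\}$ and $s=|S|$. Let $T(x)\subseteq\RR^S$ be the linear space parallel to the smallest face that contains $x$.

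\begin{lemma}\label{lem:face}
There are at least $s/3$ disjoint pairs $\{j,j'\}\subseteq S$ with $e_j-e_{j'}\in T(x)$.
\end{lemma}
\begin{proof}
By uncrossing, a maximal chain of tight sets spans all tight rank constraints. The sum of $x$ over a difference of consecutive sets in the chain is an integer, so the difference contains either no element of $S$ or at least two. Pair up these elements within each difference, leaving out at most one.
\end{proof}

\paragraph{Principal partitions.}
Let $\cM'$ be a loopless matroid on $E\neq\emptyset$ with rank function $r'$, and let $z\in\RR_+^E$. Define $\load(z)$ and $\str(z)$ as above, with $z_j$ in place of $a_{ij}x_j$. Both are monotone and $1$-Lipschitz in the $\ell_1$ norm. The \emph{density} of $z$ is $d=z(E)/r'(E)$. We call $z$ \emph{balanced} if $z\in d\cdot B(\cM')$, and then $\load(z)=\str(z)=d$. A chain of flats $\emptyset=E_0\subsetneq\dots\subsetneq E_t=E$ defines \emph{parts} $P=E_l\setminus E_{l-1}$. Each part carries the loopless minor $(\cM'|E_l)/E_{l-1}$, whose rank we denote by $r_P\ge1$. Density and balance on a part refer to this minor. The following is classical (see \cite{Fuj}).

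\begin{lemma}\label{lem:pp}
(a) In polynomial time one can find a chain such that $z$ is balanced on every part, with density in $[\str(z),\load(z)]$. We call its parts the \emph{principal partition}.

(b) If $z$ is balanced on all parts of some chain, with densities $d_P$, then $\str(z)\ge\min_Pd_P$ and $\load(z)\le\max_Pd_P$.
\end{lemma}
\begin{proof}
(a) Let $E_1$ be the largest set with $z(E_1)=\load(z)\,r'(E_1)$. It is a nonempty flat, $z$ is balanced on it, and it can be found by submodular minimization. Contract it and repeat. The densities decrease, the first is $\load(z)$, and the last is one of the ratios that define $\str(z)$.

(b) On each part write $z=d_Pv^P$ with $v^P$ in the base polytope of the minor. The $v^P$ together form a point $v\in B(\cM')$, and $(\min d_P)v\le z\le(\max d_P)v$.
\end{proof}

\paragraph{Submodular functions.}
The multilinear extension $F(x)$ is the expected value of $f$ on a set that contains each $j$ independently with probability $x_j$. For monotone submodular $f$ we have $0\le\partial_jF\le f(\{j\})$, $\partial_{jj'}F\le0$, $\partial_{jj}F=0$, and $F(tx)\ge tF(x)$ for $t\in[0,1]$. Randomized pipage rounding turns $x\in B(\cM)$ into a base $R$ with $\E[\one_R]=x$ and $\E[f(R)]\ge F(x)$ \cite{CCPV}.

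\paragraph{Model of computation.}
Matroids are given by independence oracles. We count operations on real numbers at unit cost, including $\exp$, $\log$ and square roots. ``Polynomial'' means polynomial in $n$, $1/\eps$, $k$ and the number $m$ of side constraints. We may assume $\Delta\le m+k+3$.

\section{Monitored rounding}\label{sec:alg}

The procedure has a parameter $\gamma\in(0,1/3]$, and we put $K=\lceil20/\gamma\rceil$. For each $x\in B(\cM)$ we fix a convex cone $\cC(x)\ni0$ of symmetric $S\times S$ matrices such that
\begin{equation}\label{eq:cone}
\text{each $J\in\cC(x)$ is positive semidefinite on a subspace of $T(x)$ of dimension at least $\gamma s$.}
\end{equation}
The cone matters only for submodular functions. For Theorem~\ref{thm:matroid} we take $\cC(x)=\{0\}$, $\gamma=1/3$ and $K=60$, and \eqref{eq:cone} follows from Lemma~\ref{lem:face}.

\paragraph{Monitors.}
A \emph{monitor} $(y,b,\beta,Y)$ consists of a smooth \emph{score} $y:[0,1]^N\to\RR$, a \emph{charge} $b\in\RR_+^N$, a number $\beta>0$ and a \emph{limit} $Y\ge1$. The purpose of the walk is to keep each score below its limit. We start with no monitors and with a \emph{reserve} $\rho=\one\in\RR^N$. Before each step, with $x$ the current point, any sequence of the following operations may be performed.
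\begin{itemize}
\item \emph{Open} a monitor with $y(x)=0$, $0\ne b\le\rho$ and $\beta=\|b\|_1$, and subtract $b$ from $\rho$.
\item \emph{Replace} a monitor $(y,b,\beta,Y)$ by zero or more monitors $(y^l,b^l,\beta,Y)$ with $y^l(x)=y(x)$ and $\sum_lb^l\le b$.
\end{itemize}
Replacement covers closing a monitor, splitting it, and changing its score to any other function with the same current value. When the step is taken, each monitor must be \emph{admissible}. This means that $b$ is supported on $S$, that
\begin{equation}\label{eq:spread}
\|b\|_1\ge K\|b\|_\infty>0,
\end{equation}
and that one of the following holds for some $J\in\cC(x)$:
\begin{align}
\text{\emph{heavy}:}&\quad \|b\|_1\ge K\quad\text{and}\quad\nabla^2y(x)\preceq-J;\label{eq:heavy}\\
\text{\emph{light}:}&\quad e^Y\|b\|_1^2\ge24K\beta\quad\text{and}\quad\nabla^2y(x)\preceq-J-K\diag\big((\partial_jy(x))^2\big).\label{eq:light}
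\end{align}
Derivatives are taken in the coordinates of $S$. A \emph{strategy} is an adaptive polynomial-time rule for performing operations that always ends with admissible monitors. We also require a fixed polynomial bound on the number of these monitors, on $1/\|b\|_1$, and on the partial derivatives of the scores of orders one to three on the cube.

\paragraph{The potential.}
Index the current monitors by $i$. For $y<Y_i$ let $\psi_i(y)=1/(e^{-y}-e^{-Y_i})$, and define
\[
W(x)=\sum_i\frac{\psi_i(y_i(x))}{8\beta_i}\,b_ib_i^T,\qquad
L(x)=\tfrac14\diag(\rho)+W(x),\qquad
\Phi(x)=\one^T(I-L(x))^{-1}\one.
\]
The matrix $L$ is positive semidefinite and entrywise nonnegative. When $L\prec I$, we have $\Phi=\sum_{t\ge0}\one^TL^t\one$. This is the total weight of all walks in the graph that joins elements sharing a monitor.

\paragraph{Algorithm.}
Let $\eta>0$ be a sufficiently small inverse polynomial. Let $c=0$ if no costs are given. While $s>4K$, do the following.
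\begin{itemize}
\item Let the strategy perform its operations.
\item Find a unit vector $h\in T(x)$, orthogonal to $x$, $c$ and $\nabla\Phi(x)$, with $h^T\nabla^2\Phi(x)h\le0$.
\item Find the largest $t\le\eta$ such that both $x+th$ and $x-th$ lie in $B(\cM)$. Move to one of these two points, chosen by a fair coin.
\end{itemize}
When $s\le4K$, finish by randomized pipage rounding. If costs are given, return instead a cheapest base that agrees with $x$ outside $S$. In either case, this last stage changes at most $4K$ coordinates.

\section{A local lemma for dependent rounding}\label{sec:local}

\begin{lemma}\label{lem:local}
For every strategy, the algorithm is well defined and runs in expected polynomial time. After every step, $y_i(x)<Y_i$ for all monitors. The output satisfies $\E[\one_R]=x^0$, or $c(R)\le\ip c{x^0}$ if costs are given, where $x^0$ is the starting point.
\end{lemma}

We maintain the invariant
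\begin{equation}\label{eq:inv}
y_i(x)<Y_i\ \text{ for all }i,\qquad L\prec I,\qquad\Phi\le2n.
\end{equation}
The main point is that a direction $h$ exists. The proof adapts that of \cite[Section 4]{GFL2}.

\begin{lemma}\label{lem:dir}
Suppose that \eqref{eq:inv} holds, all monitors are admissible, and $s>4K$. Given any three vectors, there is a unit vector $h\in T(x)$ orthogonal to them with $h^T\nabla^2\Phi(x)h\le0$.
\end{lemma}

\begin{proof}
Write $\psi_i$ for $\psi_i(y_i(x))$, and put $\kappa_i=1/(1-e^{y_i(x)-Y_i})$. Then $\psi_i'=\kappa_i\psi_i$ and $\psi_i''=(2\kappa_i-1)\psi_i'$. Since $W\preceq I$,
\begin{equation}\label{eq:total}
\sum_i\frac{\psi_i\|b_i\|_1^2}{8\beta_i}=\one_S^TW\one_S\le s.
\end{equation}
Let $u=(I-L)^{-1}\one$, $g_i=\nabla y_i(x)$ and $\pi_i=\psi_i'\ip{b_i}u^2/(8\beta_i)\ge0$. Let $L'$ be the derivative of $L$ along $h\in\RR^S$. Differentiating the inverse twice gives
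\begin{equation}\label{eq:second}
h^T\nabla^2\Phi\,h=\sum_i\pi_i\Big((2\kappa_i-1)\ip{g_i}h^2+h^T\nabla^2y_i\,h\Big)+2(L'u)^T(I-L)^{-1}(L'u).
\end{equation}
We impose three groups of homogeneous linear equations on $h$.

\emph{Critical monitors.} Call a monitor critical if it is heavy or if $y_i(x)>Y_i-1$. The charges sum to at most $\one_S$, so at most $s/K$ monitors are heavy. A light critical monitor has $\psi_i>e^{Y_i-1}$, so by \eqref{eq:light} it contributes more than $K$ to \eqref{eq:total}. Hence at most $2s/K$ monitors are critical. We require $\ip{g_i}h=0$ for each of them. All other monitors are light and have $\kappa_i\le2$. Let $Q=\sum\pi_ig_ig_i^T$, where the sum runs over these other monitors.

\emph{Large eigenvalues of $L$.} By \eqref{eq:spread}, $\|b_i\|_2^2\le\|b_i\|_1^2/K$, so \eqref{eq:total} gives $\tr W\le s/K$. As $L\preceq\frac14I+W$, at most $4s/K$ eigenvalues of $L$ exceed $1/2$. We require $L'u$, which is linear in $h$, to be orthogonal to their eigenvectors. The last term of \eqref{eq:second} is then at most $4\|L'u\|_2^2$. Let $V$ be the matrix with columns $\sqrt{\psi_i/(8\beta_i)}\,b_i$. Then $VV^T=W\preceq I$, and $L'u=V\xi$ for a vector $\xi$ with $\xi_i^2=\kappa_i\pi_i\ip{g_i}h^2$. Thus $\|L'u\|_2^2\le\|\xi\|_2^2\le2h^TQh$. Inserting this and \eqref{eq:heavy}, \eqref{eq:light} into \eqref{eq:second} yields
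\begin{equation}\label{eq:reduced}
h^T\nabla^2\Phi\,h\le11\,h^TQh-K\sum_{j\in S}Q_{jj}h_j^2-h^TJh,\qquad\text{where }J=\sum_i\pi_iJ_i\in\cC(x).
\end{equation}

\emph{Large eigenvalues of $Q$.} The matrix with entries $Q_{jj'}/\sqrt{Q_{jj}Q_{j'j'}}$, on the coordinates with $Q_{jj}>0$, is positive semidefinite and has trace at most $s$. At most $11s/K$ of its eigenvalues exceed $K/11$. So at most $11s/K$ further equations ensure that $11\,h^TQh\le K\sum_jQ_{jj}h_j^2$.

Together with the three given vectors, we have at most $17s/K+3<18s/K<\gamma s$ equations. By \eqref{eq:cone} they have a nonzero solution $h\in T(x)$ with $h^TJh\ge0$. For this $h$, the right side of \eqref{eq:reduced} is nonpositive.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Initially $L=I/4$ and $\Phi=4n/3$. When a monitor is opened, $\psi(0)<2$, and $bb^T/\beta\preceq\diag(b)$ by Cauchy--Schwarz. So $L$ does not increase in the semidefinite order. When a monitor is replaced, no entry of $L$ increases, and hence neither does its spectral radius or any entry of $L^t$. Both operations therefore preserve \eqref{eq:inv} and do not increase $\Phi$.

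Now consider a step from a point satisfying \eqref{eq:inv}. The matrix $(I-L)^{-1}$ is entrywise nonnegative, so its norm is at most $\Phi\le2n$. By \eqref{eq:total} and $\beta_i\le n$, each $\psi_i$ is polynomially bounded. Since $\psi_i'=\psi_i+e^{-Y_i}\psi_i^2\le\psi_i+\psi_i^2$, a small enough inverse-polynomial change of $y_i$ at most doubles $\psi_i$. In particular $y_i$ stays below $Y_i$, and the first three derivatives of $\psi_i$ stay polynomially bounded. Hence there is a fixed polynomial $\Pi$ with the following property. At all points of the cube within distance $1/\Pi$ of $x$, the scores are below their limits, $L$ differs from $L(x)$ by at most $1/(4n)$ in norm, and the third derivative of $\Phi$ along any unit vector is at most $\Pi$ in absolute value.

Take $\eta\le1/(2\Pi)$. By Taylor's theorem, a step of length $t$ increases $\Phi$ by at most $\Pi t^3\le t^2/2$. It increases $\|x\|_2^2$ by exactly $t^2$, so the squared step lengths sum to at most $n$. Thus $\Phi\le4n/3+n/2$ throughout, and \eqref{eq:inv} is maintained.

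At most $n/\eta^2$ steps have length $\eta$. No step leaves the current face, and a shorter step moves to a face of smaller dimension with probability at least $1/2$. So the expected number of shorter steps is at most $2n$. The space $T(x)$ and the length $t$ are computed by submodular minimization. The vector $h$ exists by Lemma~\ref{lem:dir}, and it is found by symmetric Gaussian elimination applied to the restriction of $\nabla^2\Phi$. Finally, the walk is a martingale that preserves $\ip cx$, which gives the claims about the output.
\end{proof}

\section{Optimization over bases with sparse linear constraints}\label{sec:degree}

\paragraph{Problem definition.}
\emph{We are given a matroid $\cM$, vectors $l,u\in\RR^m$, and a matrix $A\in\RR^{m\times N}$ whose columns have squared Euclidean norm at most $\Delta$. A base $B$ is feasible if $l\le A\one_B\le u$. We assume that a feasible base exists.}

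\begin{theorem}
For linear costs, one can find a base of cost at most $OPT$ that violates each constraint by $O(\sqrt\Delta)$. For maximizing a monotone submodular function $f$, one can find a base of expected value at least $(1-1/e-\eps)OPT$ that, with high probability, violates each constraint by $O(\eps^{-4}\sqrt\Delta)$.
\end{theorem}

\begin{proof}
Let $P=\{x\in B(\cM):l\le Ax\le u\}$. We use the positive and negative parts of the rows of $A/\sqrt\Delta$ as side constraints of rank one. For linear costs, apply Theorem~\ref{thm:matroid} to an optimal point of $P$.

For $f$, guess the element of largest singleton value in an optimal base. For all elements of larger singleton value, impose $x_j=0$ and make $f$ ignore them. Then $f(N)/n\le OPT$. The continuous greedy algorithm \cite{CCPV} returns an average $x$ of points of $P$ with $F(x)\ge(1-1/e-\eps/4)OPT$ with high probability. For monotone $f$, its analysis needs only linear optimization over $P$. Apply Theorem~\ref{thm:submod} with $f_0=f$ and $\eps/4$, and return the best base over all guesses.
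\end{proof}

\section{Minimax problems and several matroids}\label{sec:minimax}

\begin{theorem}
If $A\ge0$ has at most $\Delta\geq3$ nonzero entries per column, there is an $O(\log\Delta/\log\log\Delta)$-approximation for minimizing $\|A\one_B\|_\infty$ over the bases $B$ of a matroid.
\end{theorem}
\begin{proof}
As in \cite[Section 6]{CVZ}, find the least $\lambda$ for which some $x\in B(\cM)$ satisfies $Ax\le\lambda\one$ and vanishes on all columns with an entry above $\lambda$. The case $\lambda=0$ is trivial. Otherwise set those columns to zero and apply Theorem~\ref{thm:matroid} to the rows of $A/\lambda$, with $q_i=1$.
\end{proof}

\begin{theorem}\label{thm:multi}
Let $\cM_1,\dots,\cM_m$ be loopless matroids on subsets $N_i\subseteq N$, with each element in at most $\Delta\ge3$ of these subsets.
\begin{itemize}
\item[(a)] Let $c\in\RR^N$, and let $x\in B(\cM)$ restrict to a point of the independence polytope of each $\cM_i$. One can find a base $R$ of $\cM$ with $c(R)\le\ip cx$ such that each $R\cap N_i$ splits into $O(\log\Delta/\log\log\Delta)$ independent sets of $\cM_i$.
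\item[(b)] If each $\cM_i$ has $p$ disjoint bases, one can find $\lfloor p/(C\log\Delta)\rfloor$ disjoint subsets of $N$, each of which spans every $\cM_i$.
\end{itemize}
\end{theorem}
\begin{proof}
Part (a) is Theorem~\ref{thm:matroid} with unit weights and $q_i=1$. For (b), let $t=\lfloor p/(C\log\Delta)\rfloor\ge1$. On $N\times[t]$, take the partition matroid whose bases contain one copy of each element, and let $x\equiv1/t$. For each $i$ and each color $l\in[t]$, put a copy of $\cM_i$ on $N_i\times\{l\}$. Each copy has strength at least $p/t\ge C\log\Delta$ at $x$. If $C$ is large, Theorem~\ref{thm:matroid} shows that all strengths are positive after rounding. This says that each color class spans each $\cM_i$.
\end{proof}

\section{Multiobjective optimization with many submodular functions}\label{sec:multi}

\begin{theorem}
Let $f_1,\dots,f_k$ be monotone submodular functions with targets $V_1,\dots,V_k>0$. Suppose that one of the following holds:
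\begin{itemize}
\item each element has positive value for at most $\Delta\ge3$ functions, and $f_i(\{j\})\le\eps^6V_i/(C\log\Delta)$ for all $i,j$;
\item $\sum_i(f_i(\{j\})/V_i)^2\le(\eps^6/C)^2$ for all $j$.
\end{itemize}
In polynomial time and with high probability, one can either find a base $R$ of $\cM$ with $f_i(R)\ge(1-1/e-\eps)V_i$ for all $i$, or report correctly that no independent set meets all targets.
\end{theorem}
\begin{proof}
The multiobjective continuous greedy algorithm \cite[Lemma 7.3]{CVZ} works for any $k$. It either shows that the targets cannot be met, or finds a point $x$ of the independence polytope with $F_i(x)\ge(1-1/e-\eps/3)V_i$ for all $i$. By monotonicity we may raise $x$ to a point of $B(\cM)$. In the first case divide $f_i$ by $\eps^6V_i/(C\log\Delta)$. In the second, divide it by $\eps^6V_i/C$ and take $\Delta=3$. Apply Theorem~\ref{thm:submod}(b) with $\eps/3$. In the original scale, the additive loss is $O(\eps V_i/C)$, which is at most $\eps V_i/3$ for large $C$.
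\end{proof}

\appendix

\section{Levels and charges}\label{app:levels}

A constraint loses fractional elements during the walk, and its monitor must be renewed at smaller and smaller scales. We fix these scales here.

Let $a\in(0,1]^E$ with $E\subseteq N$, and let $\Delta\ge3$. Put $\ell^*=\lceil\log_2n\rceil+1$, $\tau_0=1$, and $\tau_\ell=(2^\ell\Delta)^{-2}$ for $\ell\ge1$. For $P\subseteq E$ let
\[
\mu_\ell(P)=\sum_{j\in P\cap S}\min\{a_j^2,\tau_\ell\}.
\]
The \emph{level} of $P$ is $0$ if $\mu_0(P)>16K\Delta$. Otherwise it is the least $\ell\in\{1,\dots,\ell^*\}$ with $\mu_\ell(P)>K\tau_\ell$, or $\ell^*+1$ if there is none. The level can only increase when $P\cap S$ shrinks. If $P$ has level $\ell$, we call $j\in P\cap S$ \emph{dominant} if $2\le\ell\le\ell^*$ and $a_j>\sqrt{\tau_\ell}$, or if $\ell=\ell^*+1$. A dominant element stays dominant as long as it stays in $P\cap S$.

A set $P$ of level $\ell\le\ell^*$ will have a monitor with charge and limit
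\begin{equation}\label{eq:charge}
b_j=\frac{2^{-\ell}\min\{a_j^2,\tau_\ell\}}{16\Delta}\quad(j\in P\cap S),\qquad
Y_0=1,\qquad Y_\ell=\log(6144\cdot64^\ell\Delta^6)\quad(\ell\ge1).
\end{equation}
An element that is charged once at each level pays at most $a_j^2/(8\Delta)$ in total. We also note that
\begin{equation}\label{eq:sum}
Y_1=O(\log\Delta),\qquad\sum_{\ell\ge2}(1+Y_\ell)\sqrt{\tau_\ell}=O(1).
\end{equation}

\begin{lemma}\label{lem:levels}
(a) If $P$ has level $\ell\le\ell^*$, its charge satisfies \eqref{eq:spread}. If $\ell=0$, then $\|b\|_1\ge K$. If $\ell\ge1$ and $\beta$ is the total charge of any set at a time when it had level $\ell$, then $e^{Y_\ell}\|b\|_1^2\ge24K\beta$.

(b) If $P$ has level $\ell\in\{2,\dots,\ell^*\}$, the nondominant elements of $P\cap S$ satisfy $\sum a_j^2\le4K\tau_\ell$.

(c) Along a decreasing sequence of sets $P\cap S$, the elements that are ever dominant satisfy $\sum a_j\le5K$.
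\end{lemma}

\begin{proof}
(a) The first two claims follow directly from the definition of the level. For $\ell\ge1$ we have $\beta\le K$, because $\mu_0\le16K\Delta$. We also have $\|b\|_1>K/(16\cdot8^\ell\Delta^3)$, so $e^{Y_\ell}\|b\|_1^2\ge24K^2$.

(b) A set of level at least $\ell\ge2$ has $\mu_{\ell-1}(P)\le K\tau_{\ell-1}=4K\tau_\ell$.

(c) Elements with $a_j\le\sqrt{\tau_{\ell^*}}\le1/n$ contribute at most $1$. Put every other element in class $l$, where $l\ge2$ is least with $a_j>\sqrt{\tau_l}$. It can be dominant only at levels $l$ and above. At the first time the level is at least $l$, the inequality $\mu_{l-1}(P)\le4K\tau_l$ shows that $P\cap S$ has at most $4K$ elements of class $l$. Their weights are at most $1$ if $l=2$, and at most $\sqrt{\tau_{l-1}}$ otherwise. The total is at most $1+4K(1+1/6)\le5K$.
\end{proof}

\section{Bounds for matroid side constraints}\label{app:matroid}

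We prove Theorem~\ref{thm:matroid} with $C=O(K)$, for any $\gamma$ and $\cC$ satisfying \eqref{eq:cone}. This will also give Theorem~\ref{thm:submod}(a).

\paragraph{Surrogates.}
For $a\in(0,1]$ and $\theta\ne0$, define
\[
z_{a,\theta}(t)=\frac1\theta\log\big(1+(e^{\theta a}-1)t\big)\in[0,a]\qquad(0\le t\le1).
\]
The function $\phi=\theta z_{a,\theta}$ satisfies $\phi''=-(\phi')^2$. For $\theta>0$ we have
\begin{equation}\label{eq:surr}
\begin{aligned}
at\le z_{a,\theta}(t)&\le\min\Big\{at+\frac{\theta a^2}8,\ \frac{e^\theta-1}\theta\,at\Big\},\\
at\ge z_{a,-\theta}(t)&\ge\max\Big\{at-\frac{\theta a^2}8,\ \frac{1-e^{-\theta}}\theta\,at\Big\}.
\end{aligned}
\end{equation}
The left inequalities are Jensen's inequality, and the additive bounds are Hoeffding's lemma. The multiplicative bounds follow from $\log(1+w)\le w$ and $e^{\pm\theta a}-1\le a(e^{\pm\theta}-1)$.

\paragraph{Trackers.}
A \emph{tracker} follows one loopless matroid on $E\subseteq N$ with weights $a\in(0,1]^E$. Its parameters are $\Delta$, a sign $\sigma\in\{+1,-1\}$, and a number $\theta>0$ with $e^\theta\le e\Delta$. The sign $+1$ controls the load and the sign $-1$ controls the strength. Put
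\[
\theta_1=\theta,\qquad\theta_\ell=\tau_\ell^{-1/2}\ \ (\ell\ge2),\qquad\lambda_0=1,\qquad\lambda_\ell=\theta_\ell/K\ \ (\ell\ge1).
\]
The tracker keeps a function $z_j$ for each $j\in E$, a chain of flats, and a \emph{label} for each part. Write $z=(z_j(x_j))_{j\in E}$ and $d_P(x)=\sum_{j\in P}z_j(x_j)/r_P$. A part $P$ with label $\ell\le\ell^*$ has a monitor with the charge and limit \eqref{eq:charge} and with a score of the form
\[
y=\sigma\lambda_\ell\,d_P+\text{constant}.
\]
The tracker uses two actions.
\begin{itemize}
\item \emph{Split $P$.} Replace $P$ by the principal partition of $z$ in its minor, which may be $P$ itself. This refines the chain. The new parts inherit the label, and the monitor of $P$, if any, is replaced by one monitor for each new part. Each receives the restriction of the charge to its own fractional elements, and its constant is chosen to keep the current value of the score.
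\item \emph{Promote $P$,} if its level $\ell$ exceeds its label. Close its monitor and set its label to $\ell$. For dominant $j\in P\cap S$, let $z_j$ be the constant $a_j$ if $\sigma=+1$ and the constant $0$ if $\sigma=-1$. For the other $j\in P\cap S$, let $z_j=z_{a_j,\sigma\theta_\ell}$. If $\ell\le\ell^*$, open a new monitor for $P$. Then split $P$.
\end{itemize}
Initially $z_j(t)=a_jt$, and there is one part $E$ with label $0$. We open its monitor if $E$ has level $0$. At the start and after each step, the tracker splits every part and then promotes parts as long as possible. At the end of this update, $z$ is balanced on every part and every label equals the level. At all times $\sigma(z_j(x_j)-a_jx_j)\ge0$ for all $j$.

The monitors are then admissible with $J=0$. The conditions on the charges are Lemma~\ref{lem:levels}(a). At level $0$ the score is linear, so the monitor is heavy. At other levels the score is a sum of functions of one variable. In a fractional coordinate, this function is constant or has the form $\varphi=\phi/(Kr_P)$ with $\phi''=-(\phi')^2$. Thus $\varphi''=-Kr_P(\varphi')^2\le-K(\varphi')^2$, and the monitor is light.

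The nonconstant surrogates have $\theta_\ell a_j\le\max\{1,\theta\}$, and $8^{\ell^*}=O(n^3)$. This gives the polynomial bounds required of a strategy. It also lets us choose $\eta$ so that one step changes $z$ by at most $1/(2n)$ in the $\ell_1$ norm. Labels only increase, so the tracker charges element $j$ at most $a_j^2/(8\Delta)$.

\begin{lemma}\label{lem:tracker}
Let $q$ and $p$ be the load and strength of the weighted matroid at the starting point. If the strategy includes the tracker, then the output satisfies
\begin{align*}
\load(\one_R)&\le\min\Big\{q+2K\Delta\theta,\ \frac{e^\theta-1}\theta(q+2)\Big\}+O\Big(K+\frac{K\log\Delta}\theta\Big)&&\text{if }\sigma=+1,\\
\str(\one_R)&\ge p-\min\{2K\Delta\theta,\ \theta p\}-O\Big(K+\frac{K\log\Delta}\theta\Big)&&\text{if }\sigma=-1.
\end{align*}
\end{lemma}

\begin{proof}
Fix an element of $E$, and follow the density $d$ of the part $P$ that contains it. After the first split, $p\le d\le q$ by Lemma~\ref{lem:pp}(a). We bound the total increase of $\sigma d$ from each of four sources.

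\emph{Steps.} While the label is $\ell\le\ell^*$, the score starts at $0$ and its value changes only in steps, by $\lambda_\ell$ times the change of $\sigma d$. By Lemma~\ref{lem:local}, these changes of $\sigma d$ sum to less than $Y_\ell/\lambda_\ell$. With label $\ell^*+1$, steps do not change $d$. So label $0$ contributes at most $1$, and by \eqref{eq:sum} the other labels contribute $O(K+K\log\Delta/\theta)$.

\emph{Splits after a step.} The part was balanced before the step, and $z$ has moved by at most $1/(2n)$. Load and strength are $1$-Lipschitz, so by Lemma~\ref{lem:pp}(a) the split changes $d$ by at most $1/n$. It changes $d$ only if $P$ shrinks, which happens fewer than $n$ times. The total is at most $1$.

\emph{Promotions to levels $\ell\ge2$.} The part is balanced before it is promoted. If $z$ changes to $z'$, then by Lemma~\ref{lem:pp}(a), monotonicity and the Lipschitz property, the promotion together with its split increases $\sigma d$ by at most
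\[
\sum_{j\in P\cap S}\max\{0,\sigma(z'_j-z_j)\}.
\]
A nondominant element has $\sigma(z_j'-z_j)\le\sigma(z_j'-a_jx_j)\le\theta_\ell a_j^2/8$ by \eqref{eq:surr}. By Lemma~\ref{lem:levels}(b), these terms sum to at most $K\sqrt{\tau_\ell}/2$. A dominant element contributes at most $a_j$ the first time and nothing afterwards. By \eqref{eq:sum} and Lemma~\ref{lem:levels}(c), the total is $O(K)$.

\emph{The promotion to level $1$,} if it occurs. Just before it, $z_j=a_jx_j$ on $P$ and $\mu_0(P)\le16K\Delta$. The same argument bounds the increase of $\sigma d$ by $2K\Delta\theta$. We may instead use the multiplicative bounds in \eqref{eq:surr}. If $\sigma=+1$, then $d\le q+2$ before the promotion, so $d\le(q+2)(e^\theta-1)/\theta$ after it. If $\sigma=-1$, then $d\ge p-2$ before, so $d\ge(p-2)(1-e^{-\theta})/\theta\ge p-\theta p-2$ after.

Hence the stated bound holds for the density of every part at the end of the walk. By Lemma~\ref{lem:pp}(b) it holds for the load or strength of $z$, and by monotonicity for that of $(a_jx_j)_j$. The last stage of the algorithm changes these quantities by at most $4K$.
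\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
We run up to four trackers for each side constraint. Two of them, one for each sign, use the weights $a_{ij}/\sqrt\Delta$, the value $3$ in place of $\Delta$, and $\theta=1$. After rescaling, Lemma~\ref{lem:tracker} gives error $O(K\sqrt\Delta)$ for both the load and the strength.

The other two use the weights $a_{ij}$ and the given $\Delta$.
\begin{itemize}
\item For $\sigma=+1$ and $q_i\ge\log\Delta$, take $\theta=\sqrt{\log\Delta/q_i}\le1$. Since $(e^\theta-1)/\theta\le1+\theta$, the error is $O(K\sqrt{q_i\log\Delta})$.
\item For $\sigma=+1$ and $q_i<\log\Delta$, take $\theta=\log(e\log\Delta/q_i)\le\log\Delta$. Since $(q_i+2)e^\theta\le3e\log\Delta$, the load is $O(K\log\Delta/\theta)$.
\item For $\sigma=-1$ and $p_i\ge\log\Delta$, take $\theta=\sqrt{\log\Delta/p_i}$. The error is $O(K\sqrt{p_i\log\Delta})$. If $p_i<\log\Delta$, this bound is trivial.
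\end{itemize}
All trackers together charge element $j$ at most $(\frac2{24}+\frac28)\sum_ia_{ij}^2/\Delta\le1/3$, so the reserve suffices. The remaining claims follow from Lemma~\ref{lem:local}.
\end{proof}

\section{Bounds for submodular functions}\label{app:submod}

We prove Theorem~\ref{thm:submod} with $2\eps$ in place of $\eps$, for $\eps\le1/2$. Put $\omega=1/\eps$ and
\[
\zeta(t)=(1-\eps)t+\frac\eps3\,t\sqrt{t+1/n}.
\]
Direct differentiation shows that on $[0,1]$,
\begin{equation}\label{eq:zeta}
(1-\eps)t\le\zeta(t)\le t,\qquad0\le\zeta'(t)\le1,\qquad\zeta''(t)\ge\frac\eps{4\sqrt{t+1/n}}.
\end{equation}
For a monotone submodular $f$ with multilinear extension $F$, define
\[
G_f(w)=\int_0^1\omega t^{\omega-1}F(tw)\,dt,\qquad\Gamma_f(x)=G_f\big((\zeta(x_j))_{j\in N}\big).
\]
Averaging along the ray is a device from non-oblivious local search \cite{FW}. Here it bounds the Hessian in terms of the gradient. The change of variables $\zeta$ then adds a positive diagonal to the Hessian. Note that $\Gamma_f(x)$ is the expected value of $f$ on a random set whose distribution does not depend on $f$.

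\begin{lemma}\label{lem:ext}
For $x\in B(\cM)$ there are symmetric $S\times S$ matrices $J_f$, depending linearly on $f$, such that for every monotone submodular $f$:
\begin{itemize}
\item[(a)] $(1-2\eps)F(x)\le\Gamma_f(x)\le F(x)$ and $0\le\partial_j\Gamma_f(x)\le f(\{j\})$;
\item[(b)] $\nabla^2\Gamma_f(x)\succeq J_f+\frac\eps{12}\diag(\nabla\Gamma_f(x))$ on $\RR^S$;
\item[(c)] $J_f$ is positive semidefinite on a subspace of $T(x)$ of dimension at least $\eps^4s/30000$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w_j=\zeta(x_j)$ and $v_j=x_j+1/n$. The gradient and Hessian of $G_f$ at $w$ are given by
\[
g_j=\int_0^1\omega t^\omega\,\partial_jF(tw)\,dt\in[0,f(\{j\})],\qquad
H_{jl}=\int_0^1\omega t^{\omega+1}\,\partial_{jl}F(tw)\,dt\le0,\qquad H_{jj}=0.
\]
We have $\partial_j\Gamma_f=\zeta'(x_j)g_j$ and $t(1-\eps)F(x)\le F(tw)\le F(x)$. Since $\int_0^1\omega t^\omega dt\ge1-\eps$, part (a) follows.

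On the coordinates of $S$, let $Z=\diag(\zeta'(x_j))$ and $D=\diag(g_j/\sqrt{v_j})$, and define
\[
J_f=ZHZ+\frac\eps8D.
\]
By \eqref{eq:zeta}, $\nabla^2\Gamma_f=ZHZ+\diag(\zeta''(x_j)g_j)\succeq J_f+\frac\eps8D$. As $\sqrt{v_j}\le3/2$, this gives (b).

For (c) we may assume that all $g_j>0$. Indeed, we can add $\delta|X|$ to $f(X)$ and let $\delta\to0$, because the eigenvalues of the restriction of $J_f$ to $T(x)$ are continuous. Integration by parts gives
\begin{equation}\label{eq:row}
\sum_{l\in N}w_l|H_{jl}|=-\int_0^1\omega t^{\omega+1}\frac d{dt}\big[\partial_jF(tw)\big]dt=(\omega+1)g_j-\omega\,\partial_jF(w)\le(\omega+1)g_j.
\end{equation}
The function $\partial_jF$ is affine in coordinate $l$, and it is nonnegative when that coordinate equals $1$. Hence $(1-tw_l)|\partial_{jl}F(tw)|\le\partial_jF(tw)$, and so $(1-w_l)|H_{jl}|\le g_j$. Together with \eqref{eq:row} and $v_l\le2w_l+1/n$, this gives
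\[
|H_{jl}|\le(\omega+2)\min\{g_j,g_l\},\qquad\sum_{l\in N}v_l|H_{jl}|\le3(\omega+2)g_j.
\]
Let $\widetilde H=D^{-1/2}ZHZD^{-1/2}$. Using $\sqrt{v_jv_l}\le(v_j+v_l)/2$ and symmetry, we bound its Frobenius norm by
\[
\|\widetilde H\|_F^2\le\sum_{j,l\in S}\frac{H_{jl}^2\sqrt{v_jv_l}}{g_jg_l}
\le\sum_{j\in S}\sum_{l\in S}\frac{|H_{jl}|}{g_l}\cdot\frac{v_l|H_{jl}|}{g_j}
\le3(\omega+2)^2s\le\frac{12s}{\eps^2}.
\]

Take the $\nu\ge s/3$ disjoint pairs of Lemma~\ref{lem:face}. The vectors $D^{1/2}(e_j-e_{j'})$ are orthogonal. Normalize them, and let $\widehat H$ be the $\nu\times\nu$ matrix of the form $\widetilde H$ in this orthonormal system. The diagonal entries of $\widehat H$ are nonnegative multiples of $-H_{jj'}$, so $\tr\widehat H\ge0$. Also $\|\widehat H\|_F\le\|\widetilde H\|_F$. Suppose that exactly $d$ eigenvalues of $\widehat H$ are at least $-\eps/8$. Then
\[
0\le\tr\widehat H\le\sqrt d\,\|\widehat H\|_F-(\nu-d)\frac\eps8 .
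\]
Either $d\ge s/6$, or $\eps s/48\le\sqrt{12ds}/\eps$. In both cases $d\ge\eps^4s/27648$. The form $\widetilde H+\frac\eps8I$ is nonnegative on the span of the $d$ corresponding eigenvectors. Applying $D^{-1/2}$ to this span gives a $d$-dimensional subspace of $T(x)$ on which $J_f$ is positive semidefinite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:submod}]
Let $\cC(x)=\{J_f:f\text{ monotone submodular}\}$. By linearity this is a convex cone, and by Lemma~\ref{lem:ext}(c) it satisfies \eqref{eq:cone} with $\gamma=\eps^4/30000$. Thus $K=O(\eps^{-4})$, and the trackers of Appendix~\ref{app:matroid} give (a). Let $x^0$ and $x^*$ be the first and last points of the walk.

For (b), fix $f=f_i$ with $i\ge1$. Let $a_j=f(\{j\})$ and $E=\{j:a_j>0\}$. We follow the level of $E$, which is never split. Let $O$ be the set of elements that have been dominant so far, and let $\bar f(X)=f(X\setminus O)$. At the start, and whenever the level changes, we close the old monitor and update $O$. If the level is $\ell\le\ell^*$, we then open a monitor with the charge and limit \eqref{eq:charge} and the score
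\[
y=\text{constant}-\lambda_\ell\Gamma_{\bar f},\qquad\text{where}\quad
\lambda_0=1,\quad\lambda_1=\frac\eps{12K},\quad\lambda_\ell=\frac\eps{12K\sqrt{\tau_\ell}}\ \ (\ell\ge2).
\]
After each step the charge is restricted to $S$. At level $0$ the monitor is heavy, by Lemmas~\ref{lem:levels}(a) and~\ref{lem:ext}(b). At other levels, every $j\in S$ has $K\lambda_\ell\,\partial_j\Gamma_{\bar f}\le K\lambda_\ell\bar f(\{j\})\le\eps/12$. Hence $K(\partial_jy)^2\le\frac\eps{12}\lambda_\ell\,\partial_j\Gamma_{\bar f}$, and the same lemmas show that the monitor is light, with $J=\lambda_\ell J_{\bar f}$.

By Lemma~\ref{lem:local}, the steps at level $\ell\le\ell^*$ decrease $\Gamma_{\bar f}(x)$ by less than $Y_\ell/\lambda_\ell$ in total. At level $\ell^*+1$ they do not change it. Adding $j$ to $O$ decreases it by at most $a_j$. So \eqref{eq:sum} and Lemma~\ref{lem:levels}(c) give
\[
F(x^*)\ge\Gamma_{\bar f}(x^*)\ge\Gamma_f(x^0)-O(K\log\Delta/\eps)\ge(1-2\eps)F(x^0)-O(\eps^{-5}\log\Delta).
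\]
Since $f(R)\ge F(x^*)-4K$, we obtain (b).

For (c), assume $f_0(N)>0$. At the start, open one monitor with charge $\frac14\one_S$, limit $1$ and score
\[
y=\frac n{\eps f_0(N)}\big(\Gamma_{f_0}(x^0)-\Gamma_{f_0}\big),
\]
and restrict its charge as $S$ shrinks. It is heavy as long as $s>4K$. Hence $F_0(x^*)\ge(1-2\eps)F_0(x^0)-\eps f_0(N)/n$, and the final pipage rounding loses nothing in expectation. The total charge on an element is at most $\frac13+\frac18+\frac14<1$. The first three derivatives of $\Gamma_f$ are bounded by $f(N)$ times a polynomial in $n$, so these rules form a strategy. Given an oracle for $F$, we can evaluate $\Gamma_f$ and its derivatives exactly, because $F$ is multilinear and $F(tw)$ is a polynomial in $t$.

It remains to treat value oracles. Sampling estimates $\Gamma_f$ and its first two derivatives within $f(N)$ times any inverse polynomial, with exponentially small failure probability. Levels and charges do not depend on these estimates, and each submodular score is a multiple of a difference of two values of $\Gamma$. By the bounds in the proof of Lemma~\ref{lem:local}, we can therefore estimate $\nabla\Phi$ and $\nabla^2\Phi$ within $\eta^2$ in norm. Choose a unit vector $h\in T(x)$ that is orthogonal to $x$ and to the estimated gradient, and whose estimated curvature is at most $\eta^2$. It exists by Lemma~\ref{lem:dir}. A step now increases $\Phi$ by at most $(\Pi+2)\eta^3$.

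We go directly to the last stage if no direction is found, or after $2n/\eta^2$ steps. For $\eta\le1/(4\Pi+8)$, invariant \eqref{eq:inv} holds as long as all estimates are accurate. Reaching the cutoff requires at least $n/\eta^2$ short steps, of which at most $n$ reduce the dimension of the face. This is exponentially unlikely. The total failure probability can thus be made less than $\eps2^{-n}/n$. Failure costs at most a further $\eps f_0(N)/n$ in (c), and it does not affect the marginals.
\end{proof}

\section{Lower bounds}\label{app:lower}

All side constraints in this section have rank one and unit weights. The first two paragraphs recall standard examples.

\paragraph{The bound $\sqrt\Delta$.}
Let $H$ be a Hadamard matrix of order $\Delta$. Let $N=[\Delta]\times\{\pm1\}$, let a base choose one sign $\sigma_j$ for each $j$, and let $x\equiv1/2$. The count on $N_i=\{(j,H_{ij}):j\in[\Delta]\}$ has error $(H\sigma)_i/2$. Since $\|H\sigma\|_2=\Delta$, some error has absolute value at least $\sqrt\Delta/2$.

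\paragraph{The logarithmic bounds.}
Let $N=[t]\times[t]$, let a base choose one element in each row, and let $x\equiv1/t$. Take every base as a set $N_i$. Then $\Delta=t^{t-1}$ and all fractional loads are $1$, but every base has some load equal to $t=\Omega(\log\Delta/\log\log\Delta)$. For Theorem~\ref{thm:multi}(b), take all $p$-subsets of $[2p]$ as the sets $N_i$, so that $\Delta\le4^p$. A set that meets all of them has more than $p$ elements, so no two such sets are disjoint.

\paragraph{The loss for submodular functions.}
Let $t\ge1$ be an integer and $d=16t^2$. Let $\cM$ be the uniform matroid of rank $d^2/2$ on the cells of a $d\times d$ grid, and let $x\equiv1/2$. The side constraints are the rows and columns, so each element lies in two of them. Call a pair of cells \emph{skew} if they share neither a row nor a column. Let $f(X)$ be the number of skew pairs that meet $X$. This is a coverage function, and $F(x)=\frac34f(N)\le3d^4/8$.

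For a base $R$, let $\sigma=2\one_R-\one$, and let $\Sigma$ be the sum of the squares of the $2d$ row and column sums of $\sigma$. Since $\sum_j\sigma_j=0$,
\[
f(R)=F(x)-\frac14\sum_{\{j,l\}\text{ skew}}\sigma_j\sigma_l=F(x)-\frac{d^2-\Sigma}8.
\]
If all errors are at most $t$, then $\Sigma\le8dt^2=d^2/2$, and so
\[
f(R)\le F(x)-\frac{d^2}{16}\le\Big(1-\frac1{1536\,t^4}\Big)F(x).
\]
Therefore Theorem~\ref{thm:submod}(c) forces error $\Omega(\eps^{-1/4})$ in Theorem~\ref{thm:submod}(a). Moreover, every distribution with marginals $x$ and nonpositive pairwise correlations has $\E[f(R)]\ge F(x)$. No such distribution keeps all errors at most $t$ with probability one.

\end{document}
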